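\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_p}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Zeta functions of orders in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic number of orders of index at most $X$ in every number field of sufficiently large degree $n$. It is a constant times $X^{\alpha_n}$, for an explicit rational number $\alpha_n\sim(3-2\sqrt2)n$. We also prove that, for all but finitely many $n$, the local zeta functions counting these orders are not finitely uniform, and hence not uniform on Frobenius sets. In particular, the number of subrings of $\Z^n$ of index $p^e$ is not always a polynomial in $p$. The obstruction is Ramanujan's $\tau$-function.
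\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zeta functions of orders}
Let $K$ be an \'etale $\Q$-algebra of degree $n$, that is, a finite product of number fields. Write $a_m(K)$ for the number of subrings of index $m$ in its maximal order; subrings always contain $1$. The series
\[
Z_K(s)=\sum_{m\geq1}a_m(K)m^{-s}=\prod_pZ_{K,p}(s)
\]
belongs to the family of zeta functions of groups and rings studied since the work of Grunewald, Segal, and Smith~\cite{GSS}. For $K=\Q^n$ it counts the subrings of $\Z^n$, and we put $f_n(p^e)=a_{p^e}(\Q^n)$. If $p$ splits completely in $K$, then $Z_{K,p}(s)=\sum_ef_n(p^e)p^{-es}$.

Two questions have guided the study of these series. The first, due to Bhargava (see~\cite{KMT}), asks for the growth of $\sum_{m\leq X}a_m(K)$. The second concerns the variation of $Z_{K,p}(s)$ with $p$. Liu~\cite{Liu} asked whether $f_n(p^e)$ is a polynomial in $p$; see also~\cite{AKKM}. Moadim-Lesimcha and Schein~\cite{MLS} showed that the local pro-isomorphic zeta functions of certain Lie lattices attached to a number field are rational functions of $p$ and $p^{-s}$ determined by the decomposition type of $p$. They asked which enumerative problems are, like theirs, uniform on Frobenius sets. Counting orders is the most basic such problem attached to a number field, and it does behave in this way for $n\leq4$~\cite{DW,Nak,Liu}. We settle both questions about orders in large degree.

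\subsection{Statement of results}
Put $N=n-1$ and, with $q$ ranging over integers,
\[
\alpha_n=\max_{0\leq q\leq N}\frac{q(N-q)+1}{N+q},\qquad
\gamma=\max_{0\leq q\leq N}\frac{q(N-q)}{N+q}.
\]
Both numbers are $(3-2\sqrt2)N+O(1/N)$.

\begin{thm}\label{thm:growth}
There is an integer $n_0$ with the following property. For every \'etale $\Q$-algebra $K$ of degree $n\geq n_0$, there is a constant $c_K>0$ such that
\[
\sum_{m\leq X}a_m(K)\sim c_KX^{\alpha_n}\qquad(X\to\infty).
\]
\end{thm}

Call a subring $R\subseteq\Z_p^n$ \emph{standard} if $\Z_p+p^{2a}\Z_p^n\subseteq R\subseteq\Z_p+p^a\Z_p^n$ for some $a\geq0$. Every lattice between these two bounds is a ring, so standard subrings are easy to count. Theorem~\ref{thm:growth} rests on the fact that all other subrings are rare.

\begin{thm}\label{thm:local}
For $n\geq n_0$ there is a constant $C_n$ such that, for all primes $p$ and all $e\geq0$, the ring $\Z_p^n$ has at most $(e+2)^{C_n}p^{\gamma e-2}$ non-standard subrings of index $p^e$.
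\end{thm}

Let $\cT$ be the set of functions $\varphi$ from the primes to $\Q$ for which there are a number field $L$ and finitely many $R_i\in\Q(X)$ such that, at almost every prime $p$ splitting completely in $L$, the value $\varphi(p)$ is one of the $R_i(p)$. This set is closed under sums and products. It contains every function that is polynomial on residue classes or on Frobenius sets.

\begin{thm}\label{thm:nonuniform}
There is an integer $e\leq880$ such that, for all but at most $881$ values of $n$, the function $p\mapsto f_n(p^e)$ does not lie in $\cT$.

Consequently, if $K$ has such a degree $n$, then no finite set of rational functions $W\in\Q(X,Y)$ gives almost all the factors $Z_{K,p}(s)$ in the form $W(p,p^{-s})$.
\end{thm}

\subsection{Overview}
A subring of $\Z_p^n$ is determined by a lattice $J\subseteq\Z_p^N$ that is closed under multiplication. If $x\in J$ and $xJ\subseteq Q\subseteq J$, then $J$ lies between $Q$ and $x^{-1}Q$. Section~\ref{sec:rich} shows that, when $J$ is well spread over the coordinates, a few random elements of $J$ nearly determine a suitable pair $(x,Q)$. The errors are proportional to a measure of how far $J$ is from the standard shape, which is what allows an exact result. A general $J$ is reduced to a well-spread one by discarding some elements of small valuation. The discarded elements act on what remains, and Lemma~\ref{lem:stable} shows that this constraint more than pays for them.

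For Theorem~\ref{thm:nonuniform}, we show in Section~\ref{sec:nonuniform} that the numbers $f_n(p^e)$ determine how many local subrings have a given index and a given number of generators. The two-generator subrings of $\Z_p^{10}$ of least index correspond to ten points of the plane that lie on no cubic. The number of such configurations involves $\tau(p)$.

\subsection{Related work and questions}
\subsubsection{Growth of orders}
The abscissa of convergence of $Z_K(s)$ is $1$ for $2\leq n\leq5$; the case $n=5$ is due to Kaplan, Marcinek, and Takloo-Bighash~\cite{KMT}. For $n\geq6$ they proved the upper bound $n/2-7/6$, which is the best we know of. The standard subrings with $a=1$ were used by Brakenhoff~\cite{Bra} to obtain lower bounds, and the lower bound $\alpha_n$ appears in work of Isham~\cite{Ish}. Sulca~\cite{Sul} proved that the abscissa depends only on $n$, building on du Sautoy and Grunewald~\cite{dSG}. Our passage from $\Q^n$ to general $K$ follows his idea. Determining most of a structure from a few of its elements is a method familiar from Sims's enumeration of $p$-groups~\cite{Sims} and from the enumeration of sets with small sumset~\cite{GM}.

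\subsubsection{Uniformity}
Polynomiality of $f_n(p^e)$ is known for $e\leq8$~\cite{AKKM}. The first zeta functions of nilpotent groups that are not finitely uniform were constructed by du Sautoy~\cite{dS}. Recently du Sautoy and Lee~\cite{dSL} announced that the normal zeta function of a free nilpotent group is not uniform on residue classes; their obstruction is the number of roots of a cubic polynomial, which is constant on Frobenius sets. The appearance of $\tau(p)$ in counts of ten points on plane cubics is known from Kaplan's work on Reed--Muller codes~\cite{Kap}. We prove the version we need in Section~\ref{sec:ten}.

\subsubsection{Small degrees}
The value of $n_0$ given by our proof is effective but very large, and we do not identify the exceptional degrees in Theorem~\ref{thm:nonuniform}. Is the abscissa equal to $\max(1,\alpha_n)$ for all $n\geq2$? Does $f_{10}(p^{20})$ already involve $\tau(p)$?

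\section{Preliminaries}

\subsection{Counting lattices}
Let $v$ be the $p$-adic valuation and write $x_+=\max(x,0)$. Let $\cO=\Z_p^N$, with coordinatewise multiplication. Lattices have rank $N$, and a lattice in $\cO$ is \emph{multiplicative} if it is closed under products. The kernel of a fixed coordinate projection gives an index-preserving bijection from the subrings of $\Z_p^n$ of finite index to the multiplicative lattices in $\cO$~\cite{Liu}. Ideals of $\cO$ always have finite index. For an ideal $\fb=\bigoplus p^{b_i}\Z_p$ we write $b=\sum b_i$.

The length of a finite abelian $p$-group $U$ is $\ell(U)=\log_p|U|$, and its \emph{layers} are the numbers $\ell(p^{l-1}U/p^lU)$ for $l\geq1$. Layers do not increase on passing to a quotient.

\begin{lem}\label{lem:count}
\begin{enumerate}
\item Let $U$ have at most $N$ generators and layers $(\mu_l)$. At most $4^Np^{\sum_lq_l(\mu_l-q_l)}$ subgroups of $U$ have a quotient with layers $(q_l)$.
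\item A lattice has at most $(t+1)^Np^{Nt}$ sublattices of index $p^t$, and equally many overlattices.
\item If the kernel and cokernel of a homomorphism $U\to U'$ have total length $k$, then $|\ell(U/p^tU)-\ell(U'/p^tU')|\leq k$ for all $t$.
\end{enumerate}
\end{lem}
\begin{proof}
By Birkhoff's formula~\cite{But} and duality, the number in (1) is
\[
\prod_lp^{q_{l+1}(\mu_l-q_l)}\gauss{\mu_l-q_{l+1}}{q_l-q_{l+1}}.
\]
At most $N$ of the Gaussian binomials differ from $1$, and each is at most four times its leading term. The Hermite normal form gives (2). For (3) it suffices to treat surjections and injections. The first case is clear, and the second is dual to it.
\end{proof}

In Sections~\ref{sec:stable} and~\ref{sec:growth} we assume that $N$ exceeds a large absolute constant. In particular $N/6\leq\gamma\leq0.172N$. When counting lattices of index at most $p^e$, we write $A\lesssim B$ if
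\[
A\leq B+C\log_p(e+2)
\]
with $C$ depending only on $N$. The \emph{exponent} of a finite set is the logarithm to base $p$ of its cardinality. To bound an exponent up to $\lesssim$, we may fix $O_N(1)$ integers of size $O_N(e)$. In particular we may fix ideals and sequences of layers.

\subsection{Lattices stable under a diagonal operator}\label{sec:stable}
For integers $0\leq q\leq m\leq N$, put $\delta(m,q)=\gamma(m+q)-q(m-q)$.

\begin{lem}\label{lem:loss}
We have $\delta(m,q)\geq\frac N{40}\min(m,N-m)$. Moreover $\delta(N,q)\geq N^2/30$ if $q<N/5$ or $q>4N/5$.
\end{lem}
\begin{proof}
If $q<N/5$ or $q>4N/5$, then $\frac{q(m-q)}{m+q}\leq\frac{q(N-q)}{N+q}\leq\frac{2N}{15}$, whence $\delta(m,q)\geq\frac N{30}(m+q)$. If $q\geq N/5$, use $\delta(m,q)=\delta(N,q)+(N-m)(q-\gamma)$ and $\delta(N,q)\geq0$.
\end{proof}

\begin{lem}\label{lem:stable}
Let $z\in\cO$ and $0\leq a\leq e$, and put $\sigma=\sum_{i\neq j}(a-v(z_i-z_j))_+$. The lattices $S$ with $p^a\cO\subseteq S\subseteq\cO$, $zS\subseteq S$ and $\ell(\cO/S)\leq q$ have exponent $\lesssim\gamma(Na+q)-\sigma/30$.
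\end{lem}
\begin{proof}
Fix the layers $(q_l)$ of $\cO/S$. Let $r=\lfloor N/5\rfloor$, and let $\theta$ be the number of $l\leq a$ with $q_l<r$ or $q_l>N-r$. By Lemmas~\ref{lem:count} and~\ref{lem:loss}, the set of all lattices with these layers has exponent
\begin{equation}\label{equ:orbit}
\lesssim\gamma(Na+q)-N^2\theta/30.
\end{equation}
They are the lattices $g\,\mathrm{diag}(p^{d_1},\dots,p^{d_N})\cO$, for $g\in\mathrm{GL}_N(\Z_p)$ and fixed $d_1\leq\dots\leq d_N$. Here $t:=d_{N-r+1}-d_r$ equals $a-\theta$. Let $\rho$ be the average of $(t-v(z_i-z_j))_+$ over all $i\neq j$. We claim that the proportion of $z$-stable lattices is $O_N(p^{-r^2\rho})$. Since $r^2\geq N^2/30$ and $\rho\geq\sigma/N^2-\theta$, the lemma follows from this claim and~\eqref{equ:orbit}.

We may assume $t>0$, and we work modulo $p^t$. Choose $g$ at random. Let $Y$ consist of the first $r$ columns of $g$, and $Y'$ of the last $r$ rows of $g^{-1}$. Stability implies $Y'zY=0$. The pair $(Y,Y')$ is uniformly distributed among the pairs with $Y'Y=0$ whose members have full rank modulo $p$. These form a proportion at least $p^{-tr^2}/16$ of all pairs of matrices of the same sizes.

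Among all pairs, orthogonality of additive characters shows that the proportion with $Y'Y=Y'zY=0$ is
\begin{equation}\label{equ:fourier}
p^{-2tr^2}\sum_{A,B\in\mathrm M_r(\Z/p^t)}\ \prod_{i=1}^N|\im(A+z_iB)|^{-1}.
\end{equation}
Indeed, if $\psi$ is a primitive character, then the average of $\psi(yCy')$ over rows $y$ and columns $y'$ is $|\im C|^{-1}$.

Choose $m=\lfloor N/2\rfloor$ disjoint pairs $\{i,j\}$ on which $(t-v(z_i-z_j))_+$ has average at least $\rho$. At most $(k+1)^rp^{2rk}$ matrices have image of length $k$. As $m>2r$, it follows that $\sum_C|\im C|^{-m}=O_N(1)$. The map $(A,B)\mapsto(A+z_iB,A+z_jB)$ has kernel of length $r^2\min(t,v(z_i-z_j))$. Hence
\[
\sum_{A,B}|\im(A+z_iB)|^{-m}|\im(A+z_jB)|^{-m}=O_N\bigl(p^{r^2\min(t,v(z_i-z_j))}\bigr).
\]
By H\"older's inequality over the $m$ pairs, \eqref{equ:fourier} is $O_N(p^{-tr^2-r^2\rho})$. This proves the claim.
\end{proof}

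\subsection{Ten points in the plane}\label{sec:ten}
Let $A_m(p)$ be the number of $m$-tuples of points of $\F_p^2$ that impose independent conditions on the polynomials of degree at most three.

\begin{pro}\label{pro:ten}
At least one of $A_9$ and $A_{10}$ does not lie in $\cT$.
\end{pro}
\begin{proof}
First, $\tau\notin\cT$. Otherwise Deligne's bound $|\tau(p)|\leq2p^{11/2}$ would give $\tau(p)=O(p^5)$ on a set of primes of positive density, contrary to the Sato--Tate theorem~\cite{BGHT}. We assume $A_9\in\cT$ and prove that
\begin{equation}\label{equ:tau}
A_{10}(p)\equiv p^3(p-1)(p^2-1)(p^2-9p+36)\,\tau(p)\pmod{\cT}.
\end{equation}
Let $p>3$. For a tuple or set $\Gamma$ of affine points, let $k(\Gamma)$ be the dimension of the space of cubic forms vanishing on it. Let $\Sigma$ be the sum of $|C(\F_p)\cap\F_p^2|^{10}$ over all nonzero cubic forms $C$ up to scalars. Then
\[
A_{10}=p^{20}-\Sigma+\sum_{\Gamma\in(\F_p^2)^{10},\ k(\Gamma)\geq2}\left(\frac{p^{k(\Gamma)}-1}{p-1}-1\right).
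\]

\emph{The last sum lies in $\cT$.} It suffices to count the sets $\Gamma$ of a given size $m\leq10$ with a given value $k(\Gamma)\geq2$. Let $F$ be the greatest common divisor of the cubics through $\Gamma$, and let $\Gamma'$ be the part of $\Gamma$ off $F$.

The divisor is a line $F$ exactly when $F$ contains at least four points of $\Gamma$, and $\Gamma'$ consists of at most four points, no three collinear. Then $k(\Gamma)=6-|\Gamma'|$. The divisor is a conic $F$ exactly when $|\Gamma'|\leq1$ and $\Gamma\cap F$ imposes seven conditions. Then $k(\Gamma)=3-|\Gamma'|$. Seven conditions are imposed exactly when $F$ is smooth and contains at least seven points of $\Gamma$, or $F$ is a pair of rational lines, one containing at least four points and the other at least three further points. In these cases we may choose $F$ and $\Gamma'$, and then choose points freely on the components of $F$. Each count is a polynomial in $p$.

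If $F=1$, then $m\leq9$ by B\'ezout's theorem. No five points of $\Gamma$ are collinear and no eight lie on a conic, so any eight or fewer impose independent conditions~\cite[Proposition~1]{EGH}. Thus $k(\Gamma)=10-m$ for $m\leq8$, and $k(\Gamma)=2$ for $m=9$. These sets are counted by subtracting the previous cases from $\binom{p^2}m$; when $m=9$ we also subtract $A_9/9!$.

\emph{The sum $\Sigma$.} We may average over the choice of the line at infinity $H$. Suppose that $C$ is geometrically irreducible and has $m$ rational points. Let $\nu$ be the number of lines containing three of them, and write $h=|C(\F_p)\cap H|$. The sums of $\binom hj$ over all $H$, for $j=0,1,2,3$, are
\begin{equation}\label{equ:lines}
p^2+p+1,\qquad m(p+1),\qquad\binom m2,\qquad\nu.
\end{equation}
As $h\leq3$, they determine $\sum_H(m-h)^{10}$. Let $G$ be the group of smooth rational points of $C$. Collinear triples in $G$ are those with a certain sum $g\in G$. Thus $6\nu=|G|^2-3|G|+2t$, where $t$ is the number of solutions of $3x=g$.

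Singular cubics form finitely many geometric $\mathrm{PGL}_3$-orbits, whose stabilizers have boundedly many components. By Lang's theorem there are boundedly many rational orbits, and the size of each is given by one of finitely many polynomials in $p$. For each orbit, $\sum_H|C(\F_p)\setminus H|^{10}$ is also given by one of finitely many polynomials. For geometrically irreducible $C$ this follows from the preceding paragraph, since $|G|\in\{p-1,p,p+1\}$ and $t\leq3$. Otherwise it is elementary, since $C(\F_p)$ is a union of lines, at most one smooth conic and at most one further point. So singular cubics contribute an element of $\cT$.

Up to $\mathrm{PGL}_3$, a smooth cubic with a marked rational point is an elliptic curve $E$ together with $g\in E(\F_p)$. Summing over smooth cubics therefore amounts to averaging over $g$, and then summing over $E$ with weight $|\mathrm{PGL}_3(\F_p)|/|\mathrm{Aut}\,E|$. The average of $t$ over $g$ is $1$. By~\eqref{equ:lines} and Newton interpolation in $h$, the average of $\sum_H(m-h)^{10}$ is a polynomial in $p$ and $m$. It has degree $10$ in $m$, with leading coefficient
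\[
(p^2+p+1)-10(p+1)+45=p^2-9p+36.
\]
By Birch's formulas~\cite{Bir}, the sum $\sum_E(p+1-|E(\F_p)|)^j/|\mathrm{Aut}\,E|$ is a polynomial in $p$ for $j\leq9$, and a polynomial minus $\tau(p)$ for $j=10$. Since $|\mathrm{PGL}_3(\F_p)|/(p^2+p+1)=p^3(p-1)(p^2-1)$, we obtain~\eqref{equ:tau}.
\end{proof}

\section{Growth}\label{sec:growth}

\subsection{Rich lattices}\label{sec:rich}
Fix $\kappa=10^6$. A multiplicative lattice $\Lambda$ contained in an ideal $\fb$ is \emph{rich in $\fb$} if
\[
\kappa\,\ell(\Lambda/(\Lambda\cap\fc))\geq\ell(\fb/\fc)\quad\text{for every ideal }\fc\subseteq\fb.
\]
In other words, a random element of $\Lambda$ lies in $\fc$ with probability at most $p^{-\ell(\fb/\fc)/\kappa}$. In particular, the $i$-th projection of $\Lambda$ is $p^{b_i}\Z_p$.

\begin{pro}\label{pro:rich}
The multiplicative lattices $\Lambda$ of index $p^e$ in $\cO$ that are rich in $\fb$ and satisfy $\ell(\fb^2/(\fb^2\cap\Lambda))=\Delta$ have exponent $\lesssim\gamma e-N\Delta/10$.
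\end{pro}

Put $r=\lceil N^{2/3}\rceil$ and $h=2r+1$. Let $B$ be a set of $\lceil N/20\rceil$ indices carrying the largest values of $b_i$. To a tuple $Z=(x_1,\dots,x_r,y_1,\dots,y_r,w)\in\fb^h$ we attach the lattice
\[
Q=p^e\fb^2+\sum_{i,j}\Z_px_iy_j.
\]
Let $(\rho_l)$ be the layers of $\fb^2/Q$, and let $\theta\leq e$ be the number of $l$ with $\rho_l>N/20$. For $u\in\Z_p^r$ write $x_u=\sum u_ix_i$.

\begin{lem}\label{lem:random}
Let $\Lambda$ be as in Proposition~\ref{pro:rich}. With probability at least $1/2$, a random $Z\in\Lambda^h$ has the following properties.
\begin{enumerate}
\item Its entries are linearly independent in $\bigoplus_{i\in B}p^{b_i}\Z_p/p^{b_i+1}\Z_p$.
\item For some $u\in\{0,\dots,p^\theta-1\}^r$, the element $x=x_u+p^\theta w$ satisfies
\[
\ell(\fb/x\cO)\lesssim(\kappa+1)r\theta,\qquad
\ell\bigl((x\Lambda+Q+p^\theta\fb^2)/(Q+p^\theta\fb^2)\bigr)\lesssim r\theta.
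\]
\end{enumerate}
\end{lem}
\begin{proof}
We exclude four events, each of probability at most $1/10$. The first is the failure of (1). By richness, the image of $\Lambda$ in the space in (1) has dimension at least $|B|/\kappa\geq h+4$, so this event has probability at most $1/16$.

Let $Q_j$ be defined like $Q$, but without $y_j$. Fix $t\leq e$, an index $j$, and $u$ modulo $p^t$. Given all entries of $Z$ other than $y_j$, the probability that $x_uy_j\in Q_j+p^t\fb^2$ is $p^{-k}$. Here $k$ is the length of the image of $x_u\Lambda$ in $\fb^2/(Q_j+p^t\fb^2)$. For each $t$ there are $rp^{rt}$ pairs $(j,u)$. By a union bound, outside a second event we have, for all $t$, $j$ and $u$,
\begin{equation}\label{equ:union1}
x_uy_j\in Q_j+p^t\fb^2\quad\Longrightarrow\quad k\lesssim rt.
\end{equation}

If $u$ is primitive, then $x_u$ is uniformly distributed in $\Lambda$. There are $(t+1)^N$ ideals between $p^t\fb$ and $\fb$. By richness and a union bound, outside a third event we have
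\begin{equation}\label{equ:union2}
\ell(\fb/(x_u\cO+p^t\fb))\lesssim\kappa rt\quad\text{for all $t\leq e$ and all primitive $u$.}
\end{equation}

Now work in $\fb^2/p^\theta\fb^2$, which has length $N\theta$. The colength of $Q_j$ in $Q$ is at most the length gained by adjoining the products with $y_j$ to those with $y_1,\dots,y_{j-1}$. So these colengths have sum at most $N\theta$, and one of them is at most $N\theta/r$. For this $j$, the module
\[
\{u\in\Z_p^r:x_uy_j\in Q_j+p^\theta\fb^2\}
\]
has colength at most $N\theta/r$. It therefore contains $p^cu'$ with $u'$ primitive and $c\leq N\theta/r^2$. Let $u$ be the reduction of $p^cu'$ modulo $p^\theta$, and put $x=x_u+p^\theta w$. The second estimate in (2) follows from~\eqref{equ:union1}. By~\eqref{equ:union2},
\[
\ell(\fb/(x\cO+p^\theta\fb))\lesssim Nc+\kappa r\theta\leq(\kappa+1)r\theta.
\]
Finally, $u$ and $\theta$ were chosen independently of $w$, whose $i$-th coordinate is uniform in $p^{b_i}\Z_p$. Outside a fourth event, the $i$-th coordinate of $x$ thus has valuation $\lesssim b_i+\theta$ for every $i$. This gives the first estimate in (2).
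\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:rich}]
In this proof $C$ denotes various absolute constants. Call $Z\in\Lambda^h$ \emph{good for $\Lambda$} if it has the properties in Lemma~\ref{lem:random}. The tuples that are good for a given $\Lambda$ form a proportion at least $\frac12p^{-h(e-b)}$ of $\fb^h$. It thus suffices to fix $Z$, bound the exponent of the set of $\Lambda$ for which $Z$ is good, and add $h(e-b)$.

Given such a $\Lambda$, take $x$ as in the lemma and put
\[
Q^*=Q+x\Lambda,\qquad I=x^{-1}Q^*,\qquad U=I/(Q^*+\langle Z\rangle),
\]
where $\langle Z\rangle$ is the $\Z_p$-span of $Z$. Then $Q^*\subseteq\fb^2$ and $Q^*+\langle Z\rangle\subseteq\Lambda\subseteq I$. Let $(\rho_l^*)$, $(\mu_l)$ and $(q_l)$ be the layers of $\fb^2/Q^*$, $U$ and $I/\Lambda$, respectively. Write
\[
D=\ell(\fb^2/Q^*)\geq\Delta,\qquad T=\ell(\fb/x\cO),\qquad q=\ell(I/\Lambda).
\]
We may fix all of these numbers. Since $\ell(I/Q^*)=b+T$ and $\ell(\cO/Q^*)=2b+D$, we have
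\begin{equation}\label{equ:index}
e=b+q+D-T.
\end{equation}
The lemma gives $\sum_{l\leq\theta}(\rho_l-\rho_l^*)\lesssim r\theta$, whence $(N/20-r)\theta\lesssim D$. Therefore
\begin{equation}\label{equ:errors}
Nr\theta\lesssim CrD,\qquad NT\lesssim CrD,\qquad T\lesssim D.
\end{equation}

There are at most $p^{r\theta}$ choices of $x$. By Lemma~\ref{lem:count}, the choices of $Q^*\supseteq Q$ have exponent
\[
\lesssim\sum_l\rho_l^*(\rho_l-\rho_l^*)\lesssim Nr\theta+ND/20.
\]
Given $x$ and $Q^*$, the choices of $\Lambda$ have exponent $\lesssim\sum q_l(\mu_l-q_l)$. Adding $h(e-b)\leq h(q+D)$, we see that the total exponent is
\begin{equation}\label{equ:total}
\lesssim(N/20+Cr)D+\sum_lq_l(h+\mu_l-q_l).
\end{equation}

Let $L$ be the number of $l$ with $\mu_l>N/10$, and let $L'=\min_{i\in B}b_i$. We need three estimates.

(a) \emph{We have $\sum_l(h+\mu_l-N)_+\leq T$.} By property (1), $\langle Z\rangle$ is a direct summand of $\fb$ of rank $h$. Also $I\subseteq x^{-1}\fb^2$, and $\fb$ has colength $T$ in $x^{-1}\fb^2$. Hence $I/\langle Z\rangle$ has rank $N-h$ and torsion of length at most $T$. The group $U$ is a quotient of it.

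(b) \emph{We have $\ell(U)\leq b+T-hL'$.} Indeed, by property (1) the image of $\langle Z\rangle$ in $\fb/\fb^2$ has length at least $hL'$.

(c) \emph{We have $L-L'\leq40(2D+T)/N$.} The group $U$ is a quotient of $I/Q^*\simeq Q^*/xQ^*$. The natural map $Q^*/xQ^*\to\fb^2/\fb^3$ has cokernel of length at most $D$, and hence kernel of length at most $D+T$. For $l>L'$, the $l$-th layer of $\fb^2/\fb^3$ is less than $N/20$. If $L>L'$, apply Lemma~\ref{lem:count}(3) with $t=L$ and $t=L'$ to get
\[
(L-L')N/10\leq(L-L')N/20+2(2D+T).
\]

For $l>L$ we have $h+\mu_l\leq\gamma$, so the $l$-th term of the sum in~\eqref{equ:total} is at most $\gamma q_l$. For $l\leq L$, Lemma~\ref{lem:loss} with $m=\min(h+\mu_l,N)$ bounds it by $\gamma(h+\mu_l+q_l)+N(h+\mu_l-N)_+$. By (a)--(c), \eqref{equ:index} and~\eqref{equ:errors},
\begin{align*}
\sum_lq_l(h+\mu_l-q_l)&\leq\gamma\bigl(q+b+T+h(L-L')\bigr)+NT\\
&\lesssim\gamma e-\gamma D+CrD.
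\end{align*}
Since $\gamma\geq N/6$ and $r=o(N)$, the bound~\eqref{equ:total} is $\lesssim\gamma e-ND/10$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Let $R\subseteq\Z_p^n$ be a subring of index $p^e$. For two coordinates $i$ and $j$, put $c_{ij}=\min_{y\in R}v(y_i-y_j)$. For each $l$, the relation $c_{ij}\geq l$ is an equivalence relation. As $l$ varies, the classes with more than $n/2$ elements are nested. Choose a coordinate lying in all of them and label it $0$. Let $J\subseteq\cO$ be the kernel of this coordinate on $R$. Then $J\cO=\bigoplus p^{a_i}\Z_p$, where $a_i=c_{0i}$.

If $a_i<l$, then the class of $i$ at depth $l$ has at most $n/2$ elements. So $c_{ij}<l$ for at least $N/3$ indices $j\geq1$. Summing over $l\leq a$ gives, for every $a$,
\begin{equation}\label{equ:contact}
\sum_{1\leq i\neq j\leq N}(a-c_{ij})_+\geq\frac N3\sum_i(a-a_i)_+.
\end{equation}

Choose an ideal $\fb\subseteq J\cO$ minimizing $\kappa\,\ell(J/(J\cap\fb))-\ell(J\cO/\fb)$. A minimum exists because $\ell(J/(J\cap\fb))\geq\ell(\cO/\fb)-e$. Put $\Lambda=J\cap\fb$. By minimality, $\Lambda$ is rich in $\fb$. Let the integer $a$ be a median of the $b_i$, and set
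\begin{gather*}
F=\ell(J/\Lambda),\qquad\Delta=\ell(\fb^2/(\fb^2\cap\Lambda)),\\
V=\sum_i|b_i-a|,\qquad E=\sum_i(a-a_i)_+.
\end{gather*}
Comparing $\fb$ with the competitor $J\cO$ gives
\begin{equation}\label{equ:F}
\kappa F\leq\sum_i(b_i-a_i)\leq V+E.
\end{equation}
The middle term is also at most $e+F$, so $F\leq e$. Thus $\Lambda$ has index at most $p^{2e}$.

Fix the chosen coordinate, the $a_i$, the ideal $\fb$, and the numbers $a$, $F$ and $\Delta$. Let $W$ be the exponent of the set of corresponding rings. We bound $W$ in three ways.

First, given $\Lambda$, the choices of $J$ have exponent $\lesssim NF$. Proposition~\ref{pro:rich} yields
\begin{equation}\label{equ:W1}
W\lesssim\gamma e+2NF-N\Delta/10.
\end{equation}

Next put $S=\Lambda+\fb^2$ and $q=\ell(\fb/S)$, so that $b+q\leq e+F$. Given $S$, the choices of $J$ have exponent $\lesssim N(F+\Delta)$. The layers $n_l$ of $\fb/\fb^2$ satisfy $\sum_l\min(n_l,N-n_l)=V$, because $a$ is a median. By Lemmas~\ref{lem:count} and~\ref{lem:loss}, the choices of $S$ have exponent $\lesssim\gamma(b+q)-NV/40$. Hence
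\begin{equation}\label{equ:W2}
W\lesssim\gamma e+2NF+N\Delta-NV/40.
\end{equation}

For the third bound, note that with positive probability a random $z\in J$ satisfies $v(z_i-z_j)\lesssim c_{ij}$ for all $i\neq j$. By~\eqref{equ:contact}, such an element satisfies
\begin{equation}\label{equ:z}
NE/3\lesssim\sum_{i\neq j}(a-v(z_i-z_j))_+.
\end{equation}
It preserves $\Lambda$ and $\fb^2$, hence $S$. The choices of $J+\fb$, together with the class $z+\fb$ in it, have exponent $\lesssim(N+1)F$. Stability of $S$ depends only on this class, so for each class that occurs we may fix one representative $z$ satisfying~\eqref{equ:z}.

Identify $\fb$ with $\cO$ by a diagonal scaling, which commutes with $z$. Then $S'=S+p^a\cO$ is $z$-stable, with $\ell(\cO/S')\leq q$ and $\ell(S'/S)\leq V$. Also $Na\leq b+V$. By Lemmas~\ref{lem:stable} and~\ref{lem:count}, the choices of $S$ have exponent $\lesssim\gamma(b+q)+2NV-NE/90$. Thus
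\begin{equation}\label{equ:W3}
W\lesssim\gamma e+4NF+N\Delta+2NV-NE/90.
\end{equation}

Average~\eqref{equ:W1}, \eqref{equ:W2} and~\eqref{equ:W3} with weights proportional to $1$, $1/20$ and $1/2000$. Together with~\eqref{equ:F}, this gives
\[
W\lesssim\gamma e+4NF-5\cdot10^{-6}N(\Delta+V+E)\leq\gamma e-10^{-6}N(\Delta+V+E).
\]
If $\Delta=V=E=0$, then $J\cO=\fb=p^a\cO$ and $p^{2a}\cO\subseteq J$, so $R$ is standard. Otherwise $W\lesssim\gamma e-2$ for large $N$, which proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:growth}}
Write $\alpha=\alpha_n$. The fraction defining $\alpha$ increases from $q$ to $q+1$ exactly when $N^2-2qN-q^2-N-q-1$ is positive. This integer is odd and decreases with $q$, so the maximum is attained at a unique $q_0$. We claim that, for some $\eta>0$ and uniformly for $\mathrm{Re}\,s\geq\alpha-\eta$,
\begin{equation}\label{equ:split}
Z_{\Q^n,p}(s)=1+p^{-1-(N+q_0)(s-\alpha)}+O(p^{-1-\eta}).
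\end{equation}

Since $\alpha>\gamma$, Theorem~\ref{thm:local} shows that the non-standard subrings contribute $O(p^{-2})$ if $\eta$ is small. The standard subrings with parameter $a$ correspond to the subgroups of $(\Z/p^a)^N$. Those whose quotient has layers $(q_l)$ have index $p^e$ with $e=\sum_{l\leq a}(N+q_l)\leq2Na$. There are at most
\[
4^Np^{\sum q_l(N-q_l)}\leq4^Np^{\alpha e-a}
\]
of them. So all parameters $a\geq2$ together contribute $O(p^{-2+4N\eta})$. The parameter $a=1$ contributes $\sum_q\gauss Nqp^{-(N+q)s}$, and $a=0$ contributes $1$. This proves~\eqref{equ:split}.

Now let $K$ be arbitrary, and let $\alpha_K$ be the abscissa of convergence of $Z_K(s)$. This series is an Euler product of cone integrals. We use the following result of du Sautoy and Grunewald~\cite[\S4]{dSG}; see also~\cite{Sul}. There are a finite Galois extension $L/\Q$, non-empty finite $\mathrm{Gal}(L/\Q)$-sets $\Omega_1,\dots,\Omega_k$ with $k\geq1$, positive integers $B_j$, and $\delta>0$ such that the product
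\[
\prod_p\Bigl(Z_{K,p}(s)\prod_{j=1}^k\bigl(1-l_j(p)\,p^{-1-B_j(s-\alpha_K)}\bigr)\Bigr)
\]
converges absolutely to a holomorphic function on $\mathrm{Re}\,s>\alpha_K-\delta$. Here $l_j(p)$ is the number of fixed points of Frobenius on $\Omega_j$, and may be chosen freely at finitely many primes.

Enlarge $L$ so that it splits $K$, and consider the sum of $\log Z_{K,p}(s)$ over the primes that split completely in $L$. By the result just quoted and Chebotarev's theorem, this sum converges for real $s>\alpha_K$. As $s$ decreases to $\alpha_K$, it is asymptotic to
\[
\frac{\sum_j|\Omega_j|}{[L:\Q]}\log\frac1{s-\alpha_K}.
\]
At these primes $Z_{K,p}=Z_{\Q^n,p}$. By~\eqref{equ:split}, the same statements therefore hold with $\alpha$ in place of $\alpha_K$ and $1$ in place of $\sum|\Omega_j|$. Hence $\alpha_K=\alpha$, $k=1$ and $|\Omega_1|=1$.

It follows that $Z_K(s)=\zeta(1+B_1(s-\alpha))H(s)$, where $\zeta$ is the Riemann zeta function, $H$ is holomorphic on $\mathrm{Re}\,s>\alpha-\delta$, and $H(\alpha)>0$. The Wiener--Ikehara theorem completes the proof.\qed

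\section{Non-uniformity}\label{sec:nonuniform}

\subsection{Recovering the number of generators}
In this section $N$ is arbitrary. A subring of $\Z_p^{N+1}$ is local exactly when its multiplicative lattice has the form $J=p\Lambda$, where $\Lambda\subseteq\cO$ and $p\Lambda^2\subseteq\Lambda$. Call such a lattice $\Lambda$ \emph{admissible}. If it has colength $c$, then the ring has index $p^{N+c}$. Put
\[
d(\Lambda)=\dim_{\F_p}\Lambda/(p\Lambda+p\Lambda^2).
\]
By Nakayama's lemma, elements of $J$ generate the ring as a $\Z_p$-algebra exactly when they span $J/(pJ+J^2)$, a space of dimension $d(\Lambda)$. Let $G(N,c)$ be the number of admissible lattices of colength $c$, and let $G(N,c,d)$ count those with $d(\Lambda)=d$. We regard these numbers as functions of $p$.

\begin{pro}\label{pro:generators}
Suppose that $G(N,c)\in\cT$ for all $N\leq860$ and $c\leq20$. Then $G(N,c,d)\in\cT$ for all $N\leq9$, all $c\leq11$ and all $d$.
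\end{pro}
\begin{proof}
Let $\varepsilon_i$ be the standard basis vectors. Call $i$ \emph{deep} for an admissible $\Lambda$ if $p\varepsilon_i\notin\Lambda$. If $\Lambda$ has colength $c$, then it has at most $2c$ deep indices. To see this, choose a set $B_1$ of at most $c$ indices whose basis vectors generate $\cO/\Lambda$. Choose a set $B_2$ of at most $c$ other indices whose basis vectors generate the same subgroup as all those outside $B_1$. For $i\notin B_1\cup B_2$, the lattice $\Lambda$ contains vectors $\varepsilon_i+y_1$ and $\varepsilon_i+y_2$ with $y_j$ supported on $B_j$. Their product is $\varepsilon_i$, so $p\varepsilon_i\in\Lambda$.

Let $H(s,m,c)$ count the admissible lattices of colength $c$ in $\Z_p^s\oplus\Z_p^m$ whose deep indices are among the first $s$. Such a lattice is given by its projection $\Lambda'$ to $\Z_p^s$, a subspace $W\subseteq\F_p^m$, and a homomorphism $\Lambda'\to\F_p^m/W$. Admissibility means that $\Lambda'$ is admissible and that the homomorphism kills $p\Lambda'^2$. Writing $u$ for the codimension of $W$, we obtain
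\begin{equation}\label{equ:moments}
H(s,m,c)=\sum_{u=0}^c\gauss mu\sum_dG(s,c-u,d)\,p^{ud}.
\end{equation}
This is a polynomial in $p^m$ of degree at most $c$, with coefficients depending on $p$. By inclusion--exclusion, the same holds for
\[
H^*(s,m,c)=\sum_j(-1)^{s-j}\binom sjH(j,m+s-j,c),
\]
which counts the lattices whose deep indices are exactly the first $s$. Write $H^*(s,N-s,c)=\sum_u\lambda_{s,u}(p)p^{uN}$. Then, for all $N\geq0$,
\[
G(N,c)=\sum_{s=0}^{2c}\sum_{u=0}^c\lambda_{s,u}(p)\binom Nsp^{uN}.
\]

For $0\leq N<(2c+1)(c+1)$, the entries $\binom NsX^{uN}$ form a confluent Vandermonde matrix, which is invertible over $\Q(X)$. If $c\leq20$, then $(2c+1)(c+1)\leq861$, so every $\lambda_{s,u}$ lies in $\cT$. Hence so do all $H^*(s,m,c)$ and $H(s,m,c)$ with $c\leq20$. Taking $m=0,1,\dots,c$ in~\eqref{equ:moments} shows that
\[
\sum_dG(s,c',d)\,p^{ud}\in\cT\qquad\text{whenever }c'+u\leq20.
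\]
For $s\leq9$ we have $0\leq d\leq9$. For $c'\leq11$ we may take $u=0,\dots,9$ and invert a Vandermonde matrix.
\end{proof}

\subsection{Two-generator subrings of least index}
\begin{lem}\label{lem:cones}
We have
\[
G(8,9,2)=\frac{p^4A_9(p)}{|\mathrm{GL}_2(\F_p)|},\qquad G(9,11,2)=\frac{p^6A_{10}(p)}{|\mathrm{GL}_2(\F_p)|}.
\]
\end{lem}
\begin{proof}
Let $n=N+1\in\{9,10\}$. A local subring with $d(\Lambda)=2$ has the form $R=\Z_p[px,py]$, where $x,y\in\Z_p^n$ have first coordinate zero. Let $\Gamma$ be the tuple of the $n$ points $(x_i,y_i)$ modulo $p$.

Modulo $p^3\Z_p^n$, the ring $R$ is spanned by the elements $p^{i+j}x^iy^j$ with $i+j\leq2$. Its image thus has length at most $3+2\cdot2+3\cdot1=10$, with equality exactly when $\Gamma$ lies on no conic. In that case the reduction modulo $p$ of $p^{-3}(R\cap p^3\Z_p^n)$ is spanned by the monomials of degree at most three. Hence $R$ has index at least $p^{3n-10}$, with equality exactly when $\Gamma$ lies on no conic and imposes independent conditions on cubics. Since $n\geq9$, the second condition implies the first. It also makes $x$ and $y$ independent modulo $p$, so that $d(\Lambda)=2$.

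The index $p^{3n-10}$ corresponds to the colength $c=2N-7$. The suitable pairs $(x,y)$ form a subset of $\cO\times\cO$ of measure $A_np^{-2-2N}$. The pairs generating a given ring are those that give a basis of $\Lambda/(p\Lambda+p\Lambda^2)$, and they have measure $p^{-2c-4}|\mathrm{GL}_2(\F_p)|$. Dividing gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonuniform}}
Let $g_m(e)$ be the number of local subrings of $\Z_p^m$ of index $p^e$, so that $g_{N+1}(N+c)=G(N,c)$. By Proposition~\ref{pro:ten}, Lemma~\ref{lem:cones} and Proposition~\ref{pro:generators}, some $g_m(e)$ with $e\leq880$ lies outside $\cT$. Take $e$ minimal with this property; clearly $e\geq1$.

Every subring of $\Z_p^n$ of finite index is uniquely a product of local subrings, indexed by a partition of the coordinates. Consider the subrings of index $p^e$ in which at least two factors have index greater than $1$. They are counted by a sum of products of functions $g_m(e')$ with $e'<e$, and this sum lies in $\cT$. A local factor of index $1$ has rank one, and $g_m(e)=0$ for $m>e+1$. Therefore
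\[
f_n(p^e)\equiv\sum_{m=2}^{e+1}\binom nmg_m(e)\pmod{\cT}.
\]
In the $\Q$-vector space of functions modulo $\cT$, the right-hand side is a nonzero polynomial in $n$ of degree at most $e+1\leq881$. It vanishes for at most $881$ values of $n$, which proves the first assertion.

Finally, suppose that finitely many rational functions $W(p,p^{-s})$ give almost all the factors $Z_{K,p}(s)$. Expand in powers of $Y$ those $W$ that occur infinitely often, and take the coefficient of $Y^e$. At the primes that split completely in $K$, this expresses $f_n(p^e)$ by finitely many rational functions of $p$. Thus $p\mapsto f_n(p^e)$ lies in $\cT$, and $n$ is one of the exceptional degrees.\qed

\begin{thebibliography}{99}

\bibitem{AKKM} S.~Atanasov, N.~Kaplan, B.~Krakoff, and J.~Menzel, \emph{Counting finite index subrings of $\Z^n$}, Acta Arith. \textbf{197} (2021), 221--246.

\bibitem{BGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 29--98.

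\bibitem{Bir} B.~J. Birch, \emph{How the number of points of an elliptic curve over a fixed prime field varies}, J. London Math. Soc. \textbf{43} (1968), 57--60.

\bibitem{Bra} J.~F. Brakenhoff, \emph{Counting problems for number rings}, Ph.D. thesis, Leiden University, 2009.

\bibitem{But} L.~M. Butler, \emph{Subgroup lattices and symmetric functions}, Mem. Amer. Math. Soc. \textbf{112} (1994), no.~539.

\bibitem{DW} B.~Datskovsky and D.~J. Wright, \emph{The adelic zeta function associated to the space of binary cubic forms II: Local theory}, J. Reine Angew. Math. \textbf{367} (1986), 27--75.

\bibitem{dS} M.~P.~F. du~Sautoy, \emph{A nilpotent group and its elliptic curve: non-uniformity of local zeta functions of groups}, Israel J. Math. \textbf{126} (2001), 269--288.

\bibitem{dSG} M.~P.~F. du~Sautoy and F.~J. Grunewald, \emph{Analytic properties of zeta functions and subgroup growth}, Ann. of Math. (2) \textbf{152} (2000), 793--833.

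\bibitem{dSL} M.~P.~F. du~Sautoy and S.~Lee, \emph{Non-PORC ideal counting in two-generator free nilpotent Lie rings}, arXiv:2611.37339.

\bibitem{EGH} D.~Eisenbud, M.~Green, and J.~Harris, \emph{Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. \textbf{33} (1996), 295--324.

\bibitem{GM} B.~Green and R.~Morris, \emph{Counting sets with small sumset and applications}, Combinatorica \textbf{36} (2016), 129--159.

\bibitem{GSS} F.~J. Grunewald, D.~Segal, and G.~C. Smith, \emph{Subgroups of finite index in nilpotent groups}, Invent. Math. \textbf{93} (1988), 185--223.

\bibitem{Ish} K.~Isham, \emph{Lower bounds for the number of subrings in $\Z^n$}, J. Number Theory \textbf{234} (2022), 363--390.

\bibitem{Kap} N.~Kaplan, \emph{Weight enumerators of Reed--Muller codes from cubic curves and their duals}, Arithmetic geometry: computation and applications, Contemp. Math., vol.~722, Amer. Math. Soc., 2019.

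\bibitem{KMT} N.~Kaplan, J.~Marcinek, and R.~Takloo-Bighash, \emph{Distribution of orders in number fields}, Res. Math. Sci. \textbf{2} (2015), Art.~6.

\bibitem{Liu} R.~I. Liu, \emph{Counting subrings of $\Z^n$ of index $k$}, J. Combin. Theory Ser. A \textbf{114} (2007), 278--299.

\bibitem{MLS} Y.~Moadim-Lesimcha and M.~M. Schein, \emph{Pro-isomorphic zeta functions of some $D^\ast$ Lie lattices of even rank}, arXiv:2205.00419.

\bibitem{Nak} J.~Nakagawa, \emph{Orders of a quartic field}, Mem. Amer. Math. Soc. \textbf{122} (1996), no.~583.

\bibitem{Sims} C.~C. Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. (3) \textbf{15} (1965), 151--166.

\bibitem{Sul} D.~Sulca, \emph{On the degree of polynomial subgroup growth of nilpotent groups}, Math. Z. \textbf{303} (2023).

\end{thebibliography}
\end{document}
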